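\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\tF}{\mathrm{F}}
\newcommand{\tFP}{\mathrm{FP}}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\abs}[1]{\lvert #1\rvert}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
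\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Finite generation along the lower central series]%
{Finite generation along the lower central series and the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finitely generated group, and let $N$ be a normal subgroup with
nilpotent quotient. We show that $N$ has the same finiteness properties
$\tF_m$ and $\tFP_m$ as $NG'$. Thus the criterion of Bieri, Neumann, Strebel,
and Renz holds for nilpotent quotients exactly as it does for abelian ones. In
particular, if the commutator subgroup $G'$ is finitely generated, then so is
every term of the lower central series of $G$.

As an application, we prove that every term of the Johnson filtration is finitely
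generated, for mapping class groups in genus $g\ge 3$, and for automorphism
groups of free groups of rank $n\ge 3$. Both bounds are sharp. Earlier results
required $g$ and $n$ to grow with the depth of the term, and did not cover the
Johnson kernel in genus $3$. We also show that, if the rational Chen Lie algebra
of a finitely generated group is finite-dimensional, then so are all its
higher-order rational Chen Lie algebras.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

\subsection{}
Write $(x,y)=xyx^{-1}y^{-1}$ for the commutator in a group $G$, and let
\[
G=\Gamma_1G\supset \Gamma_2G=G'\supset \Gamma_3G\supset\cdots,
\qquad \Gamma_{k+1}G=(G,\Gamma_kG),
\]
be the lower central series. If $G$ is finitely generated, then so is each graded
piece of the Lie algebra $\gr(G)=\bigoplus_k\Gamma_kG/\Gamma_{k+1}G$. The
subgroups $\Gamma_kG$ themselves are harder to control. For the free group
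$\FF_n$ of rank $n\ge 2$, none of them is finitely generated, apart from the first.

\subsection{}
The second term is the most accessible, because its abelianization, the Alexander
invariant $G'/G''$, is a module over a commutative ring. This module determines
the ranks $\theta_k(G)$, $k\ge 2$, of the graded pieces of $\gr(G/G'')$, which were
introduced by K.T.~Chen \cite{Ch}. Papadima and Suciu \cite{PS04} expressed the
Malcev completions of all the derived quotients $G/G^{(i)}$ in terms of that of
$G$. For $1$-formal groups, they reduced the computation of the Chen ranks to that
of a graded module defined by the cup product. Their reduction lies behind much
later work, including the recent effective formula for the Chen ranks of
arrangement groups \cite{AFRS}.

It is natural to ask how much the commutator subgroup knows about the deeper
terms of the series. The main test case has been the Johnson filtration.

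\subsection{}
\label{subs:johnson}
Let $\Mod_{g,1}$ be the mapping class group of a compact, oriented surface of genus
$g$ with one boundary component, and let $\pi$ be the fundamental group of that
surface. The {\em Johnson filtration} consists of the subgroups
\[
J^k=\ker\big(\Mod_{g,1}\to \Aut(\pi/\Gamma_{k+1}\pi)\big),\qquad k\ge 1 .
\]
The first term is the {\em Torelli group} $\I_{g,1}$, and the second is the
{\em Johnson kernel}. The same formula, with $\pi=\FF_n$, defines a filtration of
$\Aut(\FF_n)$, whose first term is denoted by $\IA_n$. For the mapping class group
$\Mod_g$ of a closed surface, one uses outer automorphisms, and the first term is
denoted by $\I_g$. In each case, $J^k$ contains $\Gamma_kJ^1$; see \cite{An}.

\subsection{}
Magnus \cite{Mag} proved that $\IA_n$ is finitely generated, and Johnson \cite{J83}
did the same for the Torelli groups in genus $g\ge 3$. The corresponding question for
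the Johnson kernel remained open for a long time; see \cite{MM}, \cite{Mo}. The
first positive results came from the study of Alexander invariants. Dimca and
Papadima \cite{DP} showed that the Johnson kernel has finite first Betti number for
$g\ge 4$, and Papadima and Suciu \cite{PS12} found an analog for $\Out(\FF_n)$.

Ershov and He \cite{EH} then proved that $J^2$ is finitely generated for $g\ge 12$,
and for $n\ge 4$. Church, Ershov, and Putman \cite{CEP} lowered the first bound to
$g\ge 4$. For $k\ge 3$, they proved that $J^k$ is finitely generated, provided
$g\ge 2k-1$, respectively $n\ge 4k-3$. For $g=3$, and for $\Out(\FF_3)$, Gaifullin
\cite{Ga} showed that $J^2$ has finitely generated abelianization. For any given surface
or free group, these results reach only finitely many terms of the filtration.

\subsection{}
We prove here that the deeper terms present no further obstruction, in any group.
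Recall that a group is of type $\tF_m$ if it has a classifying space with finite
$m$-skeleton, and of type $\tFP_m$ if its trivial module $\Z$ has a free resolution
which is finitely generated through degree $m$. Type $\tF_1$ means finitely
generated, and type $\tF_2$ means finitely presented. Our first main result is
proved in Section~\ref{sect:distortion}.

\begin{thm}
\label{thm1}
Let $G$ be a finitely generated group, let $N$ be a normal subgroup such that $G/N$
is nilpotent, and let $m\ge 1$. Then $N$ is of type $\tF_m$ if and only if $NG'$ is
of type $\tF_m$. The same is true for type $\tFP_m$.

In particular, if $G'$ is finitely generated, then $\Gamma_kG$ is finitely generated,
for all $k\ge 1$.
\end{thm}

The finiteness properties of $NG'$ are governed by the invariants $\Sigma^m$ of
Bieri, Neumann, Strebel, and Renz \cite{BNS}, \cite{BR}, \cite{Re}. So
Theorem~\ref{thm1} allows one to replace the word ``abelian'' by ``nilpotent'' in the
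main theorem of that theory; see Corollary~\ref{cor:bnsr}. The closest earlier
result known to us is due to Klinge \cite{Kl}. He gave a criterion for the finite
generation of $N$, in which the real characters of $G/N$ are replaced by a larger family of
partial orders on $G/N$. Theorem~\ref{thm1} shows that the characters suffice.

\subsection{}
In Sections \ref{sect:axes}--\ref{sect:torelli}, we settle the finite generation
problem for the Johnson filtration.

\begin{thm}
\label{thm2}
Let $G$ be one of the Torelli groups $\I_g$ or $\I_{g,1}$, with $g\ge 3$, or the group
$\IA_n$, with $n\ge 3$. Then every subgroup of $G$ which contains some term of the
lower central series of $G$ is finitely generated. In particular, $J^k$ is finitely
generated, for all $k\ge 1$.
\end{thm}

The statement is false for $g=2$ and for $n=2$; see Remark~\ref{rem:sharp}. We also
find that the groups $J^2,J^3,\dots$ all have the same higher finiteness properties
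(Corollary~\ref{cor:same}).

\subsection{}
Theorem~\ref{thm1} comes from comparing two rates of growth. Let $\chi$ be a
$G$-invariant character of a normal subgroup $H$, viewed as a height function on
the universal cover of a classifying space for $H$. Conjugation by a word of length
$\ell$ in $G$ can be realized by a map which changes heights by $O(\ell)$. On the
other hand, the value of $\chi$ on a commutator of length $\ell$ may be of order
$\ell^2$. The discrepancy produces an equivariant map which moves every point upward.
This extends the familiar fact that a character which is non-zero on the center
belongs to $\Sigma^m$; see \cite{MMV}. A related comparison appears in the work of
Cyr, Franks, Kra, and Petite \cite{CFKP} on distortion in automorphism groups of
subshifts.

For $g\ge 4$ and $n\ge 4$, Theorem~\ref{thm2} follows from Theorem~\ref{thm1} and the
results of \cite{EH}, \cite{CEP}. For $g=3$ and $n=3$, we must also prove that $G'$ is
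finitely generated. We use actions on trees, as in \cite{EH}, and the Zariski density
argument from \cite{CEP}. The additional idea is to work with pairs of commuting
subgroups normalized by the generators, rather than with commuting generators. The
proof treats all $g\ge 3$ and $n\ge 3$ together.

\subsection{}
In Section~\ref{sect:chen}, we return to the Lie algebras studied in \cite{PS04}, and
prove an infinitesimal counterpart of Theorem~\ref{thm1}.

\begin{thm}
\label{thm3}
Let $G$ be a finitely generated group. If $\theta_k(G)=0$ for some $k$, then
$\gr\big(G/G^{(i)}\big)\otimes\Q$ is finite-dimensional, for all $i\ge 2$.
\end{thm}

We conclude in Section~\ref{sect:kahler} with an application to K\"ahler groups and
quasi-projective groups, such as the groups of hyperplane arrangements.

\section{Characters and finiteness properties}
\label{sect:sigma}

This section recalls the definition of the invariants $\Sigma^m$, and the one
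theorem about them needed for Theorem~\ref{thm1}.

A {\em character} of a finitely generated group $H$ is a homomorphism
$\chi\colon H\to\R$. The classes $[\chi]$ of non-zero characters modulo positive
scalars form a sphere, $S(H)$. For a subgroup $N$, set
\[
S(H,N)=\{[\chi]\in S(H)\mid \chi(N)=0\}.
\]

Suppose $H$ is of type $\tF_m$. Choose a $K(H,1)$ with a single vertex and finite
$m$-skeleton, and let $X$ be the $m$-skeleton of its universal cover. Then $X$ is
$(m-1)$-connected, and $H$ acts on it freely and cocompactly. Given a non-zero
character $\chi$, choose a continuous function $\eta\colon X\to\R$ such that
\[
\eta(hx)=\chi(h)+\eta(x),\qquad\text{for $h\in H$ and $x\in X$}.
\]
Let $X_{\ge r}$ be the largest subcomplex on which $\eta\ge r$. As there are only
finitely many orbits of cells, there is a constant $\kappa$ such that
\begin{equation}
\label{eq:kappa}
\eta^{-1}([r,\infty))\subset X_{\ge r-\kappa},\qquad\text{for all $r$}.
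\end{equation}

\begin{definition}
\label{def:sigma}
The class $[\chi]$ belongs to $\Sigma^m(H)$ if there is a $\lambda\ge 0$ such that, for
$0\le j<m$, every map $S^j\to X_{\ge 0}$ extends to a map $D^{j+1}\to X_{\ge-\lambda}$.
\end{definition}

Now suppose $H$ is of type $\tFP_m$. Choose a free $\Z H$-resolution $F_*\to\Z$, with a
finite basis in each degree $j\le m$. A non-zero element of such an $F_j$ is
uniquely a sum $x=\sum n_{h,e}\,he$, where $h\in H$, $e$ is a basis element, and
$n_{h,e}\in\Z$. Set $v(x)=\min\{\chi(h)\mid n_{h,e}\ne 0 \text{ for some $e$}\}$, and
$v(0)=\infty$. By a cycle in $F_0$ we mean an element of augmentation zero.

\begin{definition}
\label{def:sigmaz}
The class $[\chi]$ belongs to $\Sigma^m(H;\Z)$ if there is a $\lambda\ge 0$ such that,
for $0\le j<m$, every cycle $z\in F_j$ with $v(z)\ge 0$ is the boundary of a chain $c$
with $v(c)\ge-\lambda$.
\end{definition}

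Neither definition depends on the choices made. The next theorem is due to Bieri,
Neumann, and Strebel \cite{BNS} for $m=1$, to Bieri and Renz \cite{BR} for type
$\tFP_m$, and to Renz \cite{Re} for type $\tF_m$.

\begin{theorem}
\label{thm:bnsr}
Let $H$ be a group of type $\tF_m$, and let $N$ be a subgroup containing $H'$. Then $N$
is of type $\tF_m$ if and only if $S(H,N)\subset\Sigma^m(H)$. The same holds with
$\tFP_m$ and $\Sigma^m(H;\Z)$ in place of $\tF_m$ and $\Sigma^m(H)$.
\end{theorem}

We also use three standard facts. Both finiteness properties are preserved by
extensions. Both are unchanged on passing to or from a subgroup of finite index.
Finally, all subgroups of finitely generated nilpotent groups are of type $\tF_m$, for
every $m$.

\section{Distorted characters and nilpotent quotients}
\label{sect:distortion}

In this section, we prove Theorem~\ref{thm1}. The mechanism is already visible in the
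following special case, which can be checked by hand.

\begin{example}
\label{ex:heis}
Let $Q$ be the integral Heisenberg group, with generators $x,y$ and central element
$z=(x,y)$. Suppose $Q$ acts on a group $N$, and $N\rtimes\langle z\rangle$ is finitely
generated. We claim that $N$ is finitely generated.

There is a finite set $Y\subset N$ whose translates $z^i(Y)$, $i\in\Z$, generate $N$.
Let $N(r)$ be the subgroup generated by the translates with $\abs{i}\le r$. Since $x$ and
$y$ commute with $z$, there is an integer $C\ge 1$ such that $x^{\pm1}$ and $y^{\pm1}$ map
$N(r)$ into $N(r+C)$, for all $r$. From $z^{q^2}=(x^q,y^q)$, we get
$z^{\pm q^2}(Y)\subset N(4Cq)$. For $q>4C$, this gives $N(q^2)=N(q^2-1)$. Hence
$N(q^2-1)$ is invariant under $z^{\pm1}$, and so it equals $N$.
\end{example}

\begin{definition}
\label{def:distorted}
Let $H$ be a normal subgroup of a group $G$. A character $\chi$ of $H$ is
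{\em distorted in $G$} if:
\begin{enumerate}
\item \label{d1}
$\chi(ghg^{-1})=\chi(h)$, for all $g\in G$ and $h\in H$;
\item \label{d2}
there is a finite set $Y=Y^{-1}\subset G$ such that, for each $C>0$, some product
$t=g_1\cdots g_\ell$ of elements of $Y$ lies in $H$ and satisfies $\abs{\chi(t)}>C\ell$.
\end{enumerate}
\end{definition}

Replacing $t$ by its inverse, we may always arrange in \eqref{d2} that $\chi(t)<-C\ell$.

\begin{prop}
\label{prop:distorted}
Let $\chi$ be a character of $H$ which is distorted in $G$. If $H$ is of type $\tF_m$,
then $[\chi]\in\Sigma^m(H)$. If $H$ is of type $\tFP_m$, then $[\chi]\in\Sigma^m(H;\Z)$.
\end{prop}

\begin{proof}
Assume first that $H$ is of type $\tF_m$, and let $X$ and $\eta$ be as in
Section~\ref{sect:sigma}. For $g\in Y$, conjugation by $g$ is an automorphism of $H$,
and so it is induced by a cellular self-map of the $K(H,1)$. Lifting this map, we obtain
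a cellular map $\phi_g\colon X\to X$ with
\begin{equation}
\label{eq:semilinear}
\phi_g(hx)=(ghg^{-1})\,\phi_g(x).
\end{equation}
By condition \eqref{d1}, the continuous function $\eta\circ\phi_g-\eta$ is $H$-invariant,
hence bounded. Choose $C>0$ such that $\eta\circ\phi_g\ge\eta-C$, for all $g\in Y$.

Next, choose $t=g_1\cdots g_\ell\in H$, with $g_i\in Y$, such that the number
$\varepsilon=-\chi(t)-C\ell$ is positive. Define a cellular map $\psi\colon X\to X$ by
\begin{equation}
\label{eq:psi}
\psi(x)=t^{-1}\cdot(\phi_{g_1}\circ\cdots\circ\phi_{g_\ell})(x).
\end{equation}
Since $t^{-1}(tht^{-1})=ht^{-1}$, formula \eqref{eq:semilinear} shows that $\psi$ is
$H$-equivariant. Moreover,
\begin{equation}
\label{eq:raise}
\eta(\psi(x))\ge -\chi(t)+\eta(x)-C\ell=\eta(x)+\varepsilon,
\qquad\text{for all $x\in X$}.
\end{equation}

The action of $H$ is free, and $X$ is $(m-1)$-connected. Hence there is an equivariant
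homotopy $\Delta\colon X^{(m-1)}\times[0,1]\to X$ from the inclusion to the restriction
of $\psi$. By cocompactness, there is a $\mu\ge 0$ such that
$\eta(\Delta(x,u))\ge\eta(x)-\mu$, for all $x$ and $u$.

Let $f\colon S^j\to X_{\ge0}$ be a map, with $j<m$. After a homotopy inside $X_{\ge0}$,
we may assume that $f$ takes values in $X^{(m-1)}$. Extend $f$ to a map
$\bar f\colon D^{j+1}\to X$. By \eqref{eq:raise}, there is an integer $r$ such that
$\eta\ge 0$ on the image of $\psi^r\circ\bar f$. For $0\le i<r$, we have $\eta\ge0$ on the
image of $\psi^i\circ f$, and so $\Delta$ provides a homotopy from $\psi^i\circ f$ to
$\psi^{i+1}\circ f$ along which $\eta\ge-\mu$. These homotopies, followed by the disk
$\psi^r\circ\bar f$, fill in $f$. By \eqref{eq:kappa}, the filling lies in
$X_{\ge-\mu-\kappa}$. The constant $\mu+\kappa$ does not depend on $f$, and therefore
$[\chi]\in\Sigma^m(H)$.

Assume now that $H$ is of type $\tFP_m$, and let $F_*$ and $v$ be as in
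Section~\ref{sect:sigma}. By the comparison theorem for resolutions, there are additive
chain maps $\phi_g\colon F_*\to F_*$ which lift $\id_\Z$ and satisfy
\eqref{eq:semilinear}. For a basis element $e$ of degree at most $m$, condition
\eqref{d1} gives $v(\phi_g(he))=\chi(h)+v(\phi_g(e))$. So there is a $C>0$ such that
$v(\phi_g(x))\ge v(x)-C$, for all $g\in Y$ and all $x$ of degree at most $m$.

Choose $t$ as before. Then \eqref{eq:psi} defines a $\Z H$-linear chain map $\psi$
lifting $\id_\Z$, with $v(\psi(x))\ge v(x)+\varepsilon$ in degrees at most $m$. Write
$\id-\psi=\partial\Delta+\Delta\partial$, where $\Delta$ is $\Z H$-linear. There is a
$\mu\ge0$ such that $v(\Delta(x))\ge v(x)-\mu$ in degrees less than $m$. If
$z=\partial c$ is a cycle of degree $j<m$ with $v(z)\ge0$, then
\[
z=\partial\Big(\psi^r(c)+\sum_{i=0}^{r-1}\Delta\psi^i(z)\Big).
\]
For large $r$, the chain in parentheses has $v\ge-\mu$. Thus $[\chi]\in\Sigma^m(H;\Z)$.
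\end{proof}

The lower central series supplies distorted characters at every step after the first.

\begin{lemma}
\label{lem:lcs}
Let $N$ be a normal subgroup of a group $G$, and set $N_k=N\cdot\Gamma_kG$. If $k\ge2$,
then every non-zero character of $N_k$ which vanishes on $N_{k+1}$ is distorted in $G$.
\end{lemma}

\begin{proof}
Let $\chi$ be such a character. It is $G$-invariant, since $(G,N_k)\subset N_{k+1}$.

The group $N_k/N_{k+1}$ is a quotient of $\Gamma_kG/\Gamma_{k+1}G$, and so it is
generated by the classes of the iterated commutators
\[
w(y_1,\dots,y_k)=(y_1,(y_2,\dots,(y_{k-1},y_k)\dots)),\qquad y_i\in G.
\]
Choose $y_1,\dots,y_k$ such that $c=\chi(w(y_1,\dots,y_k))$ is non-zero, and set
$Y=\{y_1^{\pm1},\dots,y_k^{\pm1}\}$. For $q\ge1$, let $t_q=w(y_1^q,\dots,y_k^q)\in N_k$.
If $\ell_0$ is the length of the word $w$, then $t_q$ is a product of $\ell_0q$ elements of
$Y$. On the other hand, the bracket of $\gr(G)$ is bilinear, and hence $\chi(t_q)=cq^k$.
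Since $k\ge2$, the ratio $\abs{\chi(t_q)}/(\ell_0q)$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We give the argument for type $\tF_m$; the one for type $\tFP_m$ is identical.

The quotient $NG'/N$ is a subgroup of the finitely generated nilpotent group $G/N$. So if
$N$ is of type $\tF_m$, then so is $NG'$.

Conversely, suppose $N_2=NG'$ is of type $\tF_m$. Assume inductively that $N_k$ is of type
$\tF_m$, for some $k\ge2$. The subgroup $N_{k+1}$ contains $N_k'$. By Lemma~\ref{lem:lcs}
and Proposition~\ref{prop:distorted},
\[
S(N_k,N_{k+1})\subset\Sigma^m(N_k).
\]
By Theorem~\ref{thm:bnsr}, the group $N_{k+1}$ is of type $\tF_m$. Since $G/N$ is nilpotent,
$N_k=N$ for large $k$, and we are done.

For the last assertion, take $m=1$ and $N=\Gamma_kG$, with $k\ge 2$.
\end{proof}

Since $S(G,N)=S(G,NG')$, Theorems~\ref{thm1} and~\ref{thm:bnsr} combine to give the
following criterion.

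\begin{corollary}
\label{cor:bnsr}
Let $G$ be a group of type $\tF_m$, and let $N$ be a normal subgroup with nilpotent
quotient. Then $N$ is of type $\tF_m$ if and only if $S(G,N)\subset\Sigma^m(G)$. The same
holds with $\tFP_m$ and $\Sigma^m(G;\Z)$ in place of $\tF_m$ and $\Sigma^m(G)$.
\end{corollary}

\begin{corollary}
\label{cor:all}
Let $G$ be a finitely generated group. If $G'$ is of type $\tF_m$, then so is every subgroup
$K$ of $G$ which contains some $\Gamma_kG$. The same holds for type $\tFP_m$.
\end{corollary}

\begin{proof}
We may take $k\ge2$. By Theorem~\ref{thm1}, the group $\Gamma_kG$ has the property in
question. So does $K/\Gamma_kG$, being a subgroup of a finitely generated nilpotent group.
\end{proof}

Both hypotheses on $N$ in Theorem~\ref{thm1} are needed.

\begin{example}
Let $G=\Z/2*\Z/2*\Z/2$, and let $N$ be the kernel of the projection onto the free product
of the first two factors. Then $G/N$ is polycyclic, and $NG'$ has finite index in $G$.
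But $N$ is a free product of infinitely many copies of $\Z/2$. So one cannot replace
``nilpotent'' by ``polycyclic''.
\end{example}

\begin{example}
Let $Q$ be as in Example~\ref{ex:heis}, let $M$ be the permutation module
$\Z[Q/\langle y\rangle]$, and let $G=M\rtimes Q$. The non-normal subgroup
$K=M\rtimes\langle x\rangle$ contains $\Gamma_3G$. The group $\langle x,z\rangle\cong\Z^2$
acts simply transitively on $Q/\langle y\rangle$. Hence $KG'\cong\Z\wr\Z^2$ is finitely
generated, while $K$ is not.
\end{example}

\section{Axes in $\R$-trees}
\label{sect:axes}

To apply Theorem~\ref{thm1}, one has to know that $G'$ is finitely generated. We now set up
a criterion for this, in terms of actions on trees.

We need a few elementary facts about isometries of an $\R$-tree; see \cite{CM}, \cite{Se}.
An isometry of translation length zero has a fixed point, and a finitely generated group
consisting of such isometries has a global fixed point. An isometry $s$ of positive
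translation length is called {\em hyperbolic}. It preserves exactly one line, its
{\em axis}. Any isometry $g$ carries the axis of $s$ to that of $gsg^{-1}$. In particular,
an isometry commuting with $s$ preserves the axis of $s$, and two commuting hyperbolic
isometries have the same axis.

\begin{definition}
A non-zero character $\chi$ of a group $G$ is {\em axial} if every isometric action of $G$
on an $\R$-tree, with translation length function $g\mapsto\abs{\chi(g)}$, has an invariant
line.
\end{definition}

For such an action, $g$ is hyperbolic precisely when $\chi(g)\ne0$. The set of
axial characters is plainly invariant under $\Aut(G)$. For finitely generated $G$, Brown
\cite[\S7]{Br} proved that, if $[\chi]\notin\Sigma^1(G)$, then $G$ acts on an $\R$-tree with
length function $\abs{\chi}$ and with no invariant line. In view of
Theorem~\ref{thm:bnsr}, this has the following consequence.

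\begin{theorem}[\cite{Br}, \cite{BNS}]
\label{thm:brown}
Let $G$ be a finitely generated group. If every non-zero character of $G$ is axial, then
$G'$ is finitely generated.
\end{theorem}

The next lemma allows us to identify the axes of elements which do not commute.

\begin{lemma}
\label{lem:pair}
Let $G$ act on an $\R$-tree. Let $A$ and $A^*$ be subgroups which commute with each other
elementwise, each containing a hyperbolic element. Then all hyperbolic elements of $G$ which
normalize $A$ have the same axis.
\end{lemma}

\begin{proof}
Let $s\in A$ and $s^*\in A^*$ be hyperbolic, and let $L$ be the axis of $s^*$. Every
hyperbolic element of $A$ commutes with $s^*$, and so has axis $L$. If $g$ normalizes $A$,
this applies to both $s$ and $gsg^{-1}$. Hence $gL=L$. If $g$ is hyperbolic, it follows
that $L$ is its axis.
\end{proof}

For the rest of this section, $G$ is a finitely generated normal subgroup of a group $\M$.
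We assume that, for the conjugation action,
\begin{equation}
\label{eq:irred}
\text{the image of $\M$ in $\GL(H_1(G;\R))$ has irreducible Zariski closure.}
\end{equation}
This is the case if $\M$ acts through a surjection onto $\SL_n(\Z)$ or $\Sp_{2g}(\Z)$,
followed by an algebraic representation. Write ${}^\gamma g=\gamma g\gamma^{-1}$. We say that
a character $\chi$ of $G$ {\em detects} an element $g\in G$ if $\chi({}^\gamma g)\ne0$, for some
$\gamma\in\M$. The following observation comes from \cite{CEP}.

\begin{lemma}
\label{lem:generic}
If $\chi$ detects each of $g_1,\dots,g_r$, then there is a single $\gamma\in\M$ such that
$\chi({}^\gamma g_i)\ne0$, for all $i$.
\end{lemma}

\begin{proof}
Each function $\gamma\mapsto\chi({}^\gamma g_i)$ is a matrix coefficient of the representation
of $\M$ on $H_1(G;\R)$. Its zero set is a proper, Zariski closed subset of the image of $\M$.
By \eqref{eq:irred}, finitely many such subsets do not cover the image.
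\end{proof}

Thus, in proving that $\chi$ is axial, we may assume that $\chi$ is non-zero on any given
finite set of elements which it detects.

\begin{prop}
\label{prop:criterion}
Let $\beta\in G$, and let $A$ and $A^*$ be subgroups of $G$. Assume that:
\begin{enumerate}
\item \label{c1} the $\M$-conjugates of $\beta$ generate $G$;
\item \label{c2} $A$ and $A^*$ commute elementwise, and $\beta$ normalizes $A$;
\item \label{c3} $\M$ is generated by the centralizer of $\beta$ and the normalizer of $A$.
\end{enumerate}
If a character $\chi$ detects an element $s\in A$ and an element $s^*\in A^*$, then $\chi$
is axial.
\end{prop}

\begin{proof}
As $\chi\ne0$, it detects $\beta$, by \eqref{c1}. Since $G$ is finitely generated, there is a
finite set $\Phi_0\subset\M$ such that the elements ${}^\gamma\beta$, $\gamma\in\Phi_0$, generate
$G$. Using \eqref{c3}, write each element of $\Phi_0$ as a product $\delta_1\cdots\delta_r$,
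where each factor centralizes $\beta$ or normalizes $A$. Let $\Phi$ be the finite set of all
initial subproducts $\delta_1\cdots\delta_i$, $0\le i\le r$, of these products. By
Lemma~\ref{lem:generic}, we may assume that $\chi$ is non-zero on ${}^\gamma\beta$, ${}^\gamma s$,
and ${}^\gamma s^*$, for all $\gamma\in\Phi$.

Let $G$ act on an $\R$-tree, with length function $\abs\chi$. For $\gamma\in\Phi$, let
$L_\gamma$ be the axis of ${}^\gamma\beta$. By Lemma~\ref{lem:pair}, applied to ${}^\gamma A$ and
${}^\gamma A^*$, the line $L_\gamma$ is also the axis of every hyperbolic element of ${}^\gamma A$.

Suppose $\gamma$ and $\gamma\delta$ belong to $\Phi$. If $\delta$ centralizes $\beta$, the first
description gives $L_{\gamma\delta}=L_\gamma$. If $\delta$ normalizes $A$, the second one does.
Hence $L_\gamma=L_1$, for all $\gamma\in\Phi$. So $L_1$ is preserved by a generating set of $G$.
\end{proof}

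\section{Automorphism groups of free groups}
\label{sect:ia}

Fix $n\ge3$. Let $x_1,\dots,x_n$ be a basis of $\FF_n$, and let $e_1,\dots,e_n$ be the
corresponding basis of $V=H_1(\FF_n;\Z)$. Magnus \cite{Mag} showed that $\IA_n$ is generated by
the automorphisms
\[
K_{ij}\colon x_i\mapsto x_jx_ix_j^{-1},\qquad K_{ijk}\colon x_i\mapsto x_i\,(x_j,x_k).
\]
Here the indices are distinct, and the basis elements other than $x_i$ are fixed. Note that
$K_{ikj}=K_{ijk}^{-1}$.

For $\varphi\in\IA_n$, let $\tau(\varphi)$ be the map which sends the class of $x\in\FF_n$ to the
class of $\varphi(x)x^{-1}$ in $\gr_2(\FF_n)=\bigwedge^2V$. This defines an
$\Aut(\FF_n)$-equivariant homomorphism $\tau\colon\IA_n\to V^*\otimes\bigwedge^2V$, with
\[
v_{ij}:=\tau(K_{ij})=e_i^*\otimes(e_j\wedge e_i),\qquad
v_{ijk}:=\tau(K_{ijk})=e_i^*\otimes(e_j\wedge e_k).
\]
The vectors $v_{ij}$, together with the vectors $v_{ijk}$ for $j<k$, form a basis. So $\tau$ is
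the abelianization map. Let $\M$ be the preimage of $\SL_n(\Z)$ in $\Aut(\FF_n)$. Then
\eqref{eq:irred} holds.

For $n\ge4$, the next result is due to Ershov and He \cite{EH}; see also \cite{CEP}.

\begin{theorem}
\label{thm:ia}
For $n\ge3$, the commutator subgroup of $\IA_n$ is finitely generated.
\end{theorem}

\begin{proof}
Let $\chi$ be a non-zero character of $\IA_n$, viewed as a linear function on
$V^*\otimes\bigwedge^2V$. By Theorem~\ref{thm:brown}, it suffices to show that $\chi$ is axial.

Signed permutation matrices show that, up to sign, the vectors $v_{ij}$ lie in a single
$\SL_n(\Z)$-orbit, and so do the vectors $v_{ijk}$. The elementary matrices
$e_i\mapsto e_i+e_k$ and $e_k\mapsto e_k+e_i$ act, respectively, by
\begin{align}
\label{eq:el1}
v_{ij}&\mapsto v_{ij}+v_{ijk},\\
\label{eq:el2}
v_{ijk}&\mapsto(e_i^*-e_k^*)\otimes\big(e_j\wedge(e_k+e_i)\big)=v_{ijk}+v_{ij}-v_{kj}-v_{kji}.
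\end{align}
By \eqref{eq:el1}, the orbit of $v_{ij}$ spans $V^*\otimes\bigwedge^2V$. Hence $\chi$ detects
every $K_{ij}$. There are now two cases.

Suppose first that $\chi$ detects the elements $K_{ijk}$. By Lemma~\ref{lem:generic}, we may
assume that $\chi$ is non-zero on all the $v_{ij}$ and $v_{ijk}$. Let $\IA_n$ act on an $\R$-tree,
with length function $\abs\chi$. Fix $i$, and let $E_i\subset\FF_n$ be the subgroup generated by
the $x_j$ with $j\ne i$. The automorphisms which fix $E_i$ pointwise and send $x_i$ to $ux_iw$,
with $u,w\in E_i$, form a group isomorphic to $E_i\times E_i$. The commutator subgroups of its two
factors,
\[
A_i=\{x_i\mapsto x_iw\mid w\in E_i'\}\quad\text{and}\quad
A_i^*=\{x_i\mapsto ux_i\mid u\in E_i'\},
\]
lie in $\IA_n$, and commute with each other. Each contains an element which $\tau$ sends to some
$v_{ijk}$, and which is therefore hyperbolic. The hyperbolic elements $K_{ij}$ and $K_{ijk}$
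belong to $E_i\times E_i$, and so they normalize $A_i$. By Lemma~\ref{lem:pair}, all Magnus
generators with first index $i$ have the same axis, $L_i$.

Given $i\ne k$, choose a third index $j$. The elements $K_{ij}$ and $K_{kj}$ commute, and hence
$L_i=L_k$. This common line is invariant under $\IA_n$.

Suppose next that $\chi$ vanishes on the orbits of the vectors $v_{ijk}$. This condition is
$\M$-invariant, and so we may also assume that $\chi(K_{ij})\ne0$, for all $i\ne j$. By
\eqref{eq:el2}, the number $\chi(K_{ij})$ does not depend on $i$. Let $\iota_j=\prod_{i\ne j}K_{ij}$
be conjugation by $x_j$. Then $\chi(\iota_j)=(n-1)\chi(K_{ij})\ne0$. Consider again an action with
length function $\abs\chi$. An automorphism fixing $x_j$ commutes with $\iota_j$. So, if $i,j,k$
are distinct, the hyperbolic element $K_{ij}$ commutes with both $\iota_j$ and $\iota_k$. It follows
that $\iota_1,\dots,\iota_n$ have a common axis. Each Magnus generator commutes with some
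$\iota_j$, and hence preserves that axis.
\end{proof}

\section{Torelli groups and the Johnson filtration}
\label{sect:torelli}

\subsection{Generators and abelianization}
\label{subs:facts}
Fix $g\ge3$. Let $S_g$ be the closed, oriented surface of genus $g$, and let $S_{g,1}$ be the
complement of an open disk in $S_g$. Set $V=H_1(S_g;\R)=H_1(S_{g,1};\R)$, and let
$\omega\in\bigwedge^2V$ be the symplectic class. There is a decomposition
\begin{equation}
\label{eq:dec}
\textstyle\bigwedge^3V=(\omega\wedge V)\oplus V_0,
\end{equation}
where $V_0$ is the kernel of the contraction $\bigwedge^3V\to V$ given by the intersection form.
The two summands are irreducible and non-isomorphic as representations of $\Sp_{2g}(\R)$, and hence
of its Zariski dense subgroup $\Sp_{2g}(\Z)$.

Write $T_c$ for the Dehn twist about a simple closed curve $c$. Let $U$ be a subsurface of genus
$p\ge 1$, bounded by two non-separating curves $c$ and $c^*$. Then $T_cT_{c^*}^{-1}$ belongs to the
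Torelli group; it is called a {\em bounding pair map} of genus $p$. We use the following results of
Johnson.

\begin{enumerate}
\item \label{j1}
The groups $\I_{g,1}$ and $\I_g$ are finitely generated \cite{J83}. Each is generated by the
conjugates, under the mapping class group, of any one bounding pair map of genus $1$ \cite{J79}.

\item \label{j2}
There is a $\Mod_{g,1}$-equivariant homomorphism $\tau\colon\I_{g,1}\to\bigwedge^3V$ such that
\begin{equation}
\label{eq:tau}
\tau(T_cT_{c^*}^{-1})=\pm\Big(\sum_{i=1}^pu_i\wedge v_i\Big)\wedge[c],
\end{equation}
where $u_1,v_1,\dots,u_p,v_p$ is a symplectic system of classes carried by $U$. It descends to a
homomorphism $\tau\colon\I_g\to\bigwedge^3V/(\omega\wedge V)$; see \cite{J80}.

\item \label{j3}
These maps induce isomorphisms $H_1(\I_{g,1};\R)\cong\bigwedge^3V$ and
$H_1(\I_g;\R)\cong\bigwedge^3V/(\omega\wedge V)$. In both cases, the commutator subgroup of the Torelli
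group has finite index in $\ker\tau=J^2$; see \cite{J85}.
\end{enumerate}

By \eqref{j3}, condition \eqref{eq:irred} holds when $G$ is a Torelli group and $\M$ is the
corresponding mapping class group. Recall also that the map $\I_{g,1}\to\I_g$ is onto. Its kernel is
the fundamental group of the unit tangent bundle of $S_g$, and so is finitely generated; see \cite{FM}.

A {\em chain} is a sequence of simple closed curves, in which consecutive curves cross exactly once,
and the other pairs are disjoint. Let $c_1,\dots,c_{2g}$ be a chain in $S_{g,1}$ or $S_g$. A regular
neighborhood of $c_1\cup c_2\cup c_3$ has genus $1$ and two boundary curves, $a$ and $a^*$. Each of
these crosses $c_4$ once, and misses the other $c_i$. By Humphries' theorem (see \cite{Hu} and
\cite[\S4.4]{FM}), the mapping class group is generated by
\begin{equation}
\label{eq:humphries}
T_a,\ T_{c_1},\ \dots,\ T_{c_{2g}}.
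\end{equation}
Set $\beta=T_aT_{a^*}^{-1}$. This is a bounding pair map of genus $1$, and it commutes with all the
generators \eqref{eq:humphries} other than $T_{c_4}$. Hence condition \eqref{c1} of
Proposition~\ref{prop:criterion} holds for $\beta$. To verify condition \eqref{c3}, we only have to
account for $T_{c_4}$.

\subsection{The closed surface of genus $3$}
The surface $S_3$ is a union of two four-holed spheres. These take over the role of the two factors of
$E_i\times E_i$ from Section~\ref{sect:ia}.

\begin{prop}
\label{prop:genus3}
Every non-zero character of $\I_3$ is axial.
\end{prop}

\begin{proof}
Let $P$ be a round sphere with four small congruent open disks removed, their centers equally spaced
along the equator. View $S_3=P\cup P^*$ as the double of $P$. Label the boundary circles of $P$, in
cyclic order, by $c_1,c_3,c_5,c_7$, and orient them as the boundary of $P$. For $i=2,4,6$, let $c_i$ be
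the double of the equatorial arc joining $c_{i-1}$ to $c_{i+1}$. Then $c_1,\dots,c_6$ is a chain. One
boundary curve, $a$, of a regular neighborhood of $c_1\cup c_2\cup c_3$ lies in $P$, where it separates
$c_1\cup c_3$ from $c_5\cup c_7$. The other, $a^*$, is its mirror image in $P^*$. The quarter turn of $P$
about the polar axis extends to an orientation-preserving homeomorphism $\rho$ of $S_3$. Choosing
the direction of the turn suitably, we have
\[
\rho(P)=P,\qquad\rho(c_1)=c_3,\qquad\rho(c_2)=c_4,\qquad\rho(c_3)=c_5.
\]

Let $D$ and $D^*$ be the subgroups of $\M=\Mod_3$ generated by the twists about curves in $P$ and in
$P^*$, respectively. Let $A$ and $A^*$ be their commutator subgroups. Any two curves in a planar surface
have algebraic intersection number zero. So $D$ and $D^*$ act on homology through abelian groups, and
$A$ and $A^*$ lie in $\I_3$.

We check the hypotheses of Proposition~\ref{prop:criterion}. The groups $D$ and $D^*$ commute with each
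other. Since $T_a\in D$ and $T_{a^*}\in D^*$, the element $\beta$ normalizes $A$. This gives \eqref{c2}.
The mapping class of $\rho$ normalizes $D$, and hence $A$. Moreover,
$T_{c_4}=\rho\,T_{c_2}\,\rho^{-1}$, and $T_{c_2}$ centralizes $\beta$. This gives \eqref{c3}.

It remains to find elements of $A$ and $A^*$ which are detected by every non-zero character. The
representation $H_1(\I_3;\R)\cong V_0$ is irreducible, so any elements with non-zero image under $\tau$
will do. Let $d=\rho(a)\subset P$, and let $d^*\subset P^*$ be its mirror image. Set
\[
s=(T_d,\beta)=(T_d,T_a)\in A,\qquad s^*=(T_{d^*},\beta)=(T_{d^*},T_{a^*}^{-1})\in A^*.
\]
We have $[a]=\pm([c_1]+[c_3])$. Hence, by \eqref{eq:tau},
\[
\tau(\beta)=\pm[c_1]\wedge[c_2]\wedge[c_3].
\]
Both $d$ and $d^*$ represent $\pm([c_3]+[c_5])$. So $T_d$ and $T_{d^*}$ fix $[c_1]$ and $[c_3]$, and send
$[c_2]$ to $[c_2]\pm([c_3]+[c_5])$. By the equivariance of $\tau$,
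\begin{equation}
\label{eq:sip}
\tau(s)=\tau(s^*)=T_d\cdot\tau(\beta)-\tau(\beta)=\pm[c_1]\wedge[c_3]\wedge[c_5].
\end{equation}
The classes $[c_1],[c_3],[c_5]$ are linearly independent, with zero pairwise intersection numbers. Their
product is thus a non-zero element of $V_0$. By \eqref{eq:dec}, it remains non-zero modulo
$\omega\wedge V$.
\end{proof}

The elements $s$ and $s^*$ are simply intersecting pair maps, and \eqref{eq:sip} is the known formula for
their images under $\tau$; see \cite{Chi}.

\subsection{Arbitrary genus}
For $g\ge4$, the next result is due to Church, Ershov, and Putman \cite{CEP}.

\begin{theorem}
\label{thm:torelli}
For $g\ge3$, the commutator subgroups of $\I_{g,1}$ and $\I_g$ are finitely generated.
\end{theorem}

\begin{proof}
Since $\I_g$ is a quotient of $\I_{g,1}$, it suffices to show that every non-zero character $\chi$ of
$\I_{g,1}$ is axial. Let $\M=\Mod_{g,1}$, and let $c_i$, $a$, $a^*$, and $\beta$ be as in
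\S\ref{subs:facts}.

Choose a regular neighborhood $U$ of $c_1\cup\dots\cup c_5$ which contains $a$ and $a^*$ in its interior.
It has genus $2$ and two boundary curves. Each of these crosses $c_6$ once, and so is non-separating. Let
$s$ be the resulting bounding pair map. It commutes with $\beta$ and with $T_{c_4}$. Hence
Proposition~\ref{prop:criterion} applies, with $A=A^*=\langle s\rangle$. If $\chi$ detects $s$, we are done.

Suppose $\chi$ does not detect $s$. In a suitable symplectic basis of $V$,
\[
\tau(s)=\pm(u_1\wedge v_1+u_2\wedge v_2)\wedge u_3 .
\]
Let $W$ be the span of the $\M$-orbit of this vector. The character $\chi$ vanishes on $W$, and so
$W\ne\bigwedge^3V$. The contraction of $\tau(s)$ is a non-zero multiple of $u_3$, and so
$W\not\subset V_0$. By \eqref{eq:dec}, we must have $W=\omega\wedge V$. Taking contractions, we see that
$\tau(s)$ is then a multiple of $\omega\wedge u_3$. This forces $g=3$. It also follows that $\chi$ is the
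pull-back of a non-zero character $\bar\chi$ of $\I_3$.

Let $\I_{3,1}$ act on an $\R$-tree, with length function $\abs\chi$. The kernel of $\I_{3,1}\surj\I_3$ is
finitely generated, and all its elements have translation length zero. Its fixed set is therefore a
non-empty, $\I_{3,1}$-invariant subtree. The group $\I_3$ acts on this subtree, with length function
$\abs{\bar\chi}$. By Proposition~\ref{prop:genus3}, there is an invariant line.
\end{proof}

\subsection{The Johnson filtration}
We can now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The group $G$ is finitely generated, and so is $G'$, by Theorems~\ref{thm:ia} and~\ref{thm:torelli}. Apply
Corollary~\ref{cor:all}, with $m=1$, and recall that $J^k\supset\Gamma_kG$.
\end{proof}

The first assertion of Theorem~\ref{thm2} passes to quotients of $G$. So it also holds for the Torelli
group of a surface with one marked point, and for the image of $\IA_n$ in $\Out(\FF_n)$.

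\begin{corollary}
\label{cor:same}
Let $G$ be as in Theorem~\ref{thm2}, and let $k\ge2$ and $m\ge1$. Then $J^k$ is of type $\tF_m$ if and only
if $J^2$ is, and likewise for type $\tFP_m$. In particular, either all of the groups $J^2,J^3,\dots$ are
finitely presented, or none is.
\end{corollary}

\begin{proof}
We have $G'\subset J^kG'\subset J^2$, and $G'$ has finite index in $J^2=\ker\tau$. Apply
Theorem~\ref{thm1}, with $N=J^k$.
\end{proof}

Our methods do not decide which of the two alternatives occurs.

\begin{remark}
\label{rem:sharp}
The bounds in Theorem~\ref{thm2} cannot be lowered. By a theorem of Nielsen, $\IA_2$ is the group of inner
automorphisms of $\FF_2$. So $J^k\cong\Gamma_k\FF_2$, which is not finitely generated for $k\ge2$. By a
theorem of Mess \cite{Me}, the group $\I_2$ is free of infinite rank, and so it has no non-trivial, finitely
generated normal subgroup. Hence no term of the Johnson filtration of $\Mod_2$ is finitely generated.
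Projecting to $\I_2$, we see that the same is true for $\Mod_{2,1}$.
\end{remark}

\section{Higher-order Chen Lie algebras}
\label{sect:chen}

For Lie algebras, a trace argument takes the place of distortion. Let $\n$ be a finite-dimensional
nilpotent Lie algebra over $\Q$. Call an $\n$-module $M$ {\em complete} if it has a filtration
$M=M_0\supset M_1\supset\cdots$ by subspaces of finite codimension, such that $\n M_r\subset M_{r+1}$ and
$M=\varprojlim M/M_r$. A continuous linear map between inverse limits of finite-dimensional spaces has
closed image. Hence, for any ideal $\mathfrak a$ of $\n$, the submodule $\mathfrak aM$ is closed, and
$M/\mathfrak aM$ is a complete $\n/\mathfrak a$-module.

\begin{lemma}
\label{lem:trace}
Let $M$ be a complete $\n$-module. If $M/\n'M$ is finite-dimensional, then so is $M$.
\end{lemma}

\begin{proof}
We use induction on $\dim\n'$, the case $\n'=0$ being clear. Otherwise, choose a non-zero element
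$z\in\n'$ which is central in $\n$. By the induction hypothesis, applied to $\n/\Q z$, the module $M/zM$ is
finite-dimensional. By completeness, $M$ is a module over $\Q[[z]]$, generated by any lift of a basis of
$M/zM$. Furthermore, $\n$ acts on $M$ by $\Q[[z]]$-linear maps.

Let $r$ be the rank of this module. On the vector space $M\otimes_{\Q[[z]]}\Q((z))$, the element $z$ acts as
a scalar, with trace $rz$. It also acts as a sum of commutators, with trace zero. So $r=0$. A finitely
generated torsion module over $\Q[[z]]$ is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $L$ be the Malcev Lie algebra of $G$, and let $L^{[i]}$ be the closure of its $i$-th derived subalgebra.
By \cite[Theorem 3.5]{PS04}, the Malcev Lie algebra of $G/G^{(i)}$ is $L/L^{[i]}$. Hence
\[
\gr\big(G/G^{(i)}\big)\otimes\Q\cong\gr\big(L/L^{[i]}\big),
\]
and we must show that $L/L^{[i]}$ is finite-dimensional. For $i=2$, this follows from the hypothesis,
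because $\gr(G/G'')$ is generated in degree $1$.

Suppose $\n=L/L^{[i]}$ is finite-dimensional, for some $i\ge2$. Then $\n$ is nilpotent,
$\n'=L^{[1]}/L^{[i]}$, and $M=L^{[i]}/L^{[i+1]}$ is a complete $\n$-module. Let $E$ be the quotient of
$L^{[1]}/L^{[i+1]}$ by the closed ideal $\n'M$. It is a central extension,
\[
0\to M/\n'M\to E\to\n'\to0 .
\]
The bracket of $E$ factors through $\bigwedge^2\n'$. So $E'$ is finite-dimensional, and hence closed. It
follows that $E'$ contains the image of $L^{[2]}$, which in turn contains $M/\n'M$, since $i\ge2$. By
Lemma~\ref{lem:trace}, the module $M$ is finite-dimensional. This completes the induction.
\end{proof}

\begin{example}
If $G$ and $G'$ are finitely generated, then $G/G''$ is polycyclic, and so $\theta_k(G)=0$ for large $k$.
Thus all the rational Chen Lie algebras $\gr(G/G^{(i)})\otimes\Q$ are finite-dimensional, for each group $G$
from Theorem~\ref{thm2}.
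\end{example}

\section{K\"ahler groups and arrangement groups}
\label{sect:kahler}

Corollary~\ref{cor:bnsr} can be applied whenever $\Sigma^1(G)$ is known. Let $X$ be a connected, compact
K\"ahler manifold, with fundamental group $G$. A holomorphic surjection $f\colon X\to C$ onto a curve, with
connected generic fiber, makes $C$ into an orbifold, whose cone points record the multiple fibers. It induces
a surjection $f_*\colon G\surj\pi_1^{\mathrm{orb}}(C)$. Call $f$ a {\em hyperbolic fibration} if this orbifold
has negative Euler characteristic. Delzant \cite{De} proved that $[\chi]\notin\Sigma^1(G)$ if and only if
$\chi$ factors through $f_*$, for some hyperbolic fibration $f$.

\begin{theorem}
\label{thm:kahler}
Let $X$ be a connected, compact K\"ahler manifold, with fundamental group $G$.
\begin{enumerate}
\item \label{k1}
The kernel of an epimorphism $\nu\colon G\surj Q$ onto a nilpotent group is finitely generated if and only if
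\[
\nu^*H^1(Q;\R)\cap f^*H^1(C;\R)=0,
\]
for every hyperbolic fibration $f\colon X\to C$.
\item \label{k2}
If $X$ has no hyperbolic fibration with $b_1(C)>0$, then $\Gamma_kG$ is finitely generated, for all $k$.
Otherwise, $\Gamma_kG$ is not finitely generated, for any $k\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The characters of $G$ which vanish on $\ker\nu$ form the subspace $\nu^*H^1(Q;\R)$. Those which factor through
$f_*$ form the subspace $f^*H^1(C;\R)$. So \eqref{k1} follows from Delzant's theorem and
Corollary~\ref{cor:bnsr}. For \eqref{k2}, take $Q=G/\Gamma_kG$.
\end{proof}

\begin{remark}
The analog of Delzant's theorem for smooth quasi-projective varieties appears in the preprints of Rogov
\cite{Ro} and Liu \cite{Li}. With that result as input, the same proof gives Theorem~\ref{thm:kahler} for such
varieties, and in particular for complements of complex hyperplane arrangements.
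\end{remark}

\end{document}
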